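\documentclass{article}
\usepackage{amssymb, amsmath, amsthm, enumerate}

\newcommand{\Aut}{\textnormal{Aut}}
\newcommand{\inv}{^{-1}}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\nat}{{\mathbb N}}
\newcommand{\real}{{\mathbb R}}
\newcommand{\ganz}{{\mathbb Z}}
\newcommand{\UF}{{\mathcal U}}
\newcommand{\PF}{{\mathcal P}}
\newcommand{\cont}{2^{\aleph_0}}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Exam}[Def]{Example}
\theoremstyle{plain}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Tm}[Def]{Theorem}
\newtheorem{Claim}[Def]{Claim}

\begin{document}

\title{Boundary-transitive graphs and a large-scale version of Hilbert's fifth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify, up to quasi-isometry, the separable geodesic hyperbolic spaces of finite asymptotic dimension, not necessarily proper, whose isometry group is unbounded and transitive on the boundary: their convex cores are trees or symmetric spaces of rank one.
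The proof rests on a general theorem in which finite asymptotic dimension takes the place of local compactness.
It also shows that a complete separable homogeneous geodesic space has finite asymptotic dimension if and only if it is quasi-isometric to a connected Lie group.
\end{abstract}

\section{Introduction}

Woess~\cite{W} raised the problem of describing the locally finite graphs with infinitely many ends whose automorphisms permute the ends transitively.
By M\"oller~\cite{M} and Nevo~\cite{N} they are quasi-isometric to trees, and Hamann~\cite{H1} found the corresponding theorem without local finiteness.
The same problem can be posed for the boundary of a hyperbolic graph, where there need not be any cuts to start from.
Caprace, Cornulier, Monod and Tessera~\cite[Theorem~8.1]{CCMT} solved it for locally compact hyperbolic groups: only trees and symmetric spaces of rank one occur.
Their proof uses the solution of Hilbert's fifth problem, so local compactness is essential to it.

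Our first theorem obtains the same list from finite asymptotic dimension.
This condition holds for every vertex-transitive locally finite hyperbolic graph, but also for all trees and for the curve graphs of compact surfaces~\cite{BF}.
As in~\cite{H1}, we write $G(x,R)$ for the subgraph induced by the vertices at distance at most $R$ from the orbit of~$x$.

\begin{Tm}\label{main}
Let $G$ be a connected hyperbolic graph with infinite boundary such that $\Aut(G)$ is transitive on $\partial G$ and has unbounded orbits on~$VG$.
Assume that $G$ has finite asymptotic dimension and is quasi-isometric to a graph with fewer than $\cont$ vertices.
Then for every $x\in VG$ there is an $R\in\nat$ such that $G(x,R)$ is quasi-isometric to a tree or to a rank one symmetric space of non-compact type, and $G-G(x,R)$ contains no geodesic ray of~$G$.
\end{Tm}

The theorem covers separable geodesic spaces, as one sees by joining any two points at distance at most~$1$.
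It fails without the assumption on the dimension, because of the infinite-dimensional hyperbolic space.

Woess also asked about vertex-transitive groups that fix an end; see~\cite{H1,M2}.
A locally finite hyperbolic graph with a vertex-transitive group that fixes a boundary point is quasi-isometric to a tree~\cite[Corollary~C]{CCMT}.
This is false for countable graphs.
It becomes true again if the group is transitive on the remaining boundary points.
That is a special case of our second theorem, which needs no assumption on the dimension and in which both cardinal bounds are optimal.

\begin{Tm}\label{small}
Let $G$ be a connected hyperbolic graph with infinite boundary and fewer than $\cont$ vertices.
If a group acts coboundedly on $G$ with fewer than $\cont$ orbits on $\partial G$, then $G$ is quasi-isometric to a tree.
\end{Tm}

The step from Theorem~\ref{small} to Theorem~\ref{main} is a dichotomy that assumes no transitivity on the boundary.
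For proper spaces it is a theorem of Margolis~\cite{Ma}.

\begin{Tm}\label{discrete}
Let $G$ be a connected hyperbolic graph of finite asymptotic dimension with infinite boundary that is quasi-isometric to a graph with at most $\kappa\ge\aleph_0$ vertices.
Let $\Gamma$ act coboundedly on $G$ without fixing a point of $\partial G$.
Then this action is quasi-conjugate to an isometric action on a rank one symmetric space of non-compact type or on a connected graph with at most $\kappa$ vertices.
\end{Tm}

\bigskip

The main tool is Theorem~\ref{approx}, which has nothing to do with hyperbolicity.
It finds an approximate subgroup in any isometric action on a space of finite asymptotic dimension.
Combined with Hrushovski's models for approximate subgroups~\cite{Hr}, it gives a large-scale Gleason--Yamabe theorem for arbitrary topological groups.

\begin{Tm}\label{GY}
Let a topological group act continuously by isometries on a metric space of finite asymptotic dimension.
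Then it has a symmetric identity neighbourhood $W$ with bounded orbits such that the open subgroup $\langle W\rangle$, with the word metric of~$W$, is quasi-isometric to a connected Lie group.
\end{Tm}

In particular, a connected Polish group that is locally bounded in the sense of Rosendal~\cite{R} and has finite asymptotic dimension is quasi-isometric to a connected Lie group.
For spaces we obtain the following.

\begin{Tm}\label{homog}
A complete separable geodesic metric space with transitive isometry group has finite asymptotic dimension if and only if it is quasi-isometric to a connected Lie group.
\end{Tm}

The classical precedent is the theorem of Gleason and Palais~\cite{GP}, in which finite topological dimension replaces local compactness for locally arcwise connected groups.
Theorem~\ref{GY} assumes nothing about the local structure of the group.

\section{Preliminaries}

\subsection{Actions and dimension}

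Graphs are connected and carry their path metrics, and connected Lie groups carry left-invariant Riemannian metrics.
We write $B_r(Y)$ for the set of points at distance at most $r$ from some point of~$Y$.
A metric space has {\em asymptotic dimension} at most $n$ if for every $r$ it has a partition into uniformly bounded sets such that each set of diameter at most $r$ meets at most $n+1$ of them.

Groups act isometrically and from the left.
If $\Gamma$ acts on a space with base point~$o$, we put $|g|=d(o,go)$ and give $\Gamma$ the left-invariant pseudometric $d(g,h)=|g\inv h|$.
Bounded subsets of $\Gamma$ are understood in this sense.
The action is {\em cobounded} if $B_c(\Gamma o)$ is the whole space for some~$c$.
Two actions of $\Gamma$ are {\em quasi-conjugate} if there is a quasi-isometry $\varphi$ between the spaces such that $d(\varphi(gx),g\varphi(x))$ is bounded independently of $g$ and~$x$.

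\subsection{Hyperbolic graphs}

We refer to~\cite{BS} for hyperbolic spaces that need not be proper.
Let $G$ be a hyperbolic graph and let $(x|y)_w$ denote the Gromov product.
We choose $\delta$ so large that
$$(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta\quad\text{and}\quad |(v|z)_w+(w|z)_v-d(v,w)|\le\delta$$
for all $v,w\in VG$ and $x,y,z\in VG\cup\partial G$.
We also require that, for vertices $x,y$, the product $(x|y)_w$ is within $\delta$ of the distance from $w$ to any $x$--$y$ geodesic.
The boundary $\partial G$ is complete in a visual metric, and a bounded set of automorphisms acts on it by uniformly bi-Lipschitz maps.

An automorphism $a$ is {\em hyperbolic} if $k\mapsto a^ko$ is a quasi-isometric embedding of~$\ganz$.
Then $a$ fixes precisely two boundary points $a^\pm=\lim_{k\to\pm\infty}a^ko$, and its positive powers converge to $a^+$ uniformly outside any neighbourhood of~$a^-$.
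The {\em limit set} $\Lambda(\Gamma)$ consists of the accumulation points of $\Gamma o$ in~$\partial G$.
It is all of $\partial G$ if the action is cobounded.
The following facts go back to Gromov; see \cite[Theorems~2.6--2.9]{H2} and \cite[Proposition~3.1]{CCMT}.

\begin{Tm}\label{Gromov}
If $\Gamma$ is unbounded, then $\Lambda(\Gamma)\ne\emptyset$.
If $\Lambda(\Gamma)$ is infinite, then it is perfect and the points $a^+$ with $a\in\Gamma$ hyperbolic are dense in it.
In this case either $\Gamma$ fixes a boundary point or the pairs $(a^+,a^-)$ are dense in $\Lambda(\Gamma)^2$.\qed
\end{Tm}

In the last case $\Gamma$ is {\em of general type}, and it has no finite orbit on~$\partial G$.
We shall also use the theorems of Margolis~\cite[Corollary~G]{Ma} and Manning~\cite[Theorem~4.6]{Man} in the following form.

\begin{Tm}\label{Margolis}
Let $G$ be a hyperbolic graph with infinite boundary that is quasi-isometric to a locally finite graph.
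Every cobounded action on $G$ without a fixed point in $\partial G$ is quasi-conjugate to an action on a rank one symmetric space of non-compact type or on a locally finite graph.\qed
\end{Tm}

\begin{Tm}\label{Manning}
A graph is quasi-isometric to a tree if there is an $r$ such that, whenever a vertex $x$ lies on a $y$--$z$ geodesic, every $y$--$z$ path meets $B_r(x)$.\qed
\end{Tm}

\subsection{Approximate subgroups and locally compact groups}

A symmetric subset $W\ni1$ of a group is an {\em approximate subgroup} if $W^2$ is covered by finitely many left translates of~$W$.
Let $H=\langle W\rangle$.
A {\em model} of $H$ is a map $f\colon H\to L$ to a locally compact group with the following two properties.
\begin{enumerate}[1.]
\item There is a compact, symmetric, conjugation-invariant {\em error set} $C\ni 1$ in $L$ such that $f(gh)\in f(g)f(h)C$ for all $g,h\in H$.
\item A subset of $H$ lies in a power of $W$ if and only if its image is relatively compact.
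\end{enumerate}
Note that $f(g\inv)\in f(g)\inv C^2$.
The next theorem is due to Hrushovski~\cite[Theorem~4.2]{Hr}; another proof is in~\cite{KP}.

\begin{Tm}\label{Hrushovski}
For every approximate subgroup $W$ the group $\langle W\rangle$ has a model.\qed
\end{Tm}

For the three parts of the next theorem see \cite[Theorem~2.8]{C}, \cite[Section~3]{GM} and \cite[Theorem~4.6]{MZ}, respectively.

\begin{Tm}\label{LC}
Let $L$ be a compactly generated locally compact group.
\begin{enumerate}[(i)]
\item The elements with relatively compact conjugacy class form a closed subgroup.
\item If this subgroup is $L$, then $L$ has a compact, topologically characteristic subgroup with quotient $\real^n\times\ganz^m$ for some $n,m$.
\item If $L/L^\circ$ is compact, then the quotient of $L$ by some compact normal subgroup is a Lie group with finitely many components.\qed
\end{enumerate}
\end{Tm}

\section{Asymptotic dimension and approximate subgroups}

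In this section we prove the theorem on which the rest of the paper is built.
Let $\Gamma$ act on a metric space $X$.
A {\em neighbourhood system} is a non-empty family $\UF$ of bounded symmetric subsets of $\Gamma$, each containing~$1$, such that for all $U_1,U_2\in\UF$ and $g\in\Gamma$ some member of $\UF$ lies in $U_1\cap gU_2g\inv$.
It need not come from a group topology.

\begin{Exam}\label{system}
Suppose that $X=B_c(Z)$ for a set $Z$ of at most $\kappa\ge\aleph_0$ points.
The sets
$$U_F=\{g\in\Gamma\mid d(x,gx)\le 2c\text{ for all }x\in F\},$$
with $F\sub X$ finite and non-empty, form a neighbourhood system.
For each $g\in\Gamma$ and $x\in F$ choose a point of $Z$ within distance $c$ of~$gx$.
Sorting the elements $g$ by these choices partitions $\Gamma$ into at most $\kappa$ sets $T$ with $T\inv T\sub U_F$.
In particular, $\langle U_F\rangle$ has index at most $\kappa$ in~$\Gamma$.
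\end{Exam}

A {\em $U$-walk} is a sequence $g_0,\ldots,g_m$ in $\Gamma$ with $g_i\inv g_{i+1}\in U$ for all $i<m$.
The {\em $U$-components} of a set $Y\sub\Gamma$ are the classes of elements joined by $U$-walks inside~$Y$.
Let $U[R]$ be the set of all $g_0\inv g_m$, where $g_0,\ldots,g_m$ is a $U$-walk of diameter at most~$R$.
The sets $U[R]$ are bounded and symmetric, their union is $\langle U\rangle$, and $U[R_1]U[R_2]\sub U[R_1+R_2]$.

\begin{Tm}\label{approx}
Let $X$ have finite asymptotic dimension and let $\UF$ be a neighbourhood system.
Then there are $U\in\UF$ and $D\ge0$ with $U\sub U[D]$ such that for every $R$ there is an $R'$ with the following properties.
\begin{enumerate}[(i)]
\item Finitely many left translates of $U[D]$ cover $U[R]$.
\item $U[R]\sub U'[R']\,U[D]$ for every $U'\in\UF$.
\end{enumerate}
In particular, $U[D]$ is an approximate subgroup that generates $\langle U\rangle$.
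\end{Tm}

We shall show that, if the theorem fails, then cocycles of bounded support are coboundaries of cochains of bounded support.
This allows us to lower the dimension step by step until we reach a contradiction.
Detecting dimension by local cohomology is an idea of Alexandroff, brought to the large scale by Dranishnikov~\cite{Dr}.
The cubes we use are those of discrete homology theory~\cite{BCW}.

Let $S\sub\Gamma$ and $U\in\UF$.
A {\em $k$-cube} of $(S,U)$ is a map $q\colon\{0,1\}^k\to S$ such that $q(u)\inv q(v)\in U$ whenever $u$ and $v$ differ in one coordinate.
Fixing one coordinate gives its $2k$ {\em faces}.
A {\em $k$-cochain} is a function $\alpha$ from the $k$-cubes to $\ganz/2\ganz$.
Its {\em coboundary} $\nabla\alpha$ assigns to a $(k+1)$-cube the sum of the values of $\alpha$ on its faces, and $\alpha$ is a {\em cocycle} if $\nabla\alpha=0$.
The only $(-1)$-cochain is zero.
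A cochain is {\em carried} by $Y\sub\Gamma$ if it vanishes on all cubes that do not lie in~$Y$.
Any two faces of a cube meet or are joined by an edge, so we have the following.
\begin{itemize}
\item[$(*)$] Those faces of a cube of $(S,U)$ that lie in $Y$ all lie in the same $U$-component of~$Y$.
\end{itemize}

Call a pair $(U,D)$ with $U\in\UF$ and $D\ge0$ {\em good} if it satisfies both of the following conditions.
\begin{enumerate}[(a)]
\item For every $R$ there is a $U'\in\UF$ such that finitely many left translates of $U[D]$ cover $U'[R]$.
\item For every $R$ and every $U'\in\UF$ we have $U[R]\sub U'[2R+2D]\,U[2D]$.
\end{enumerate}

\begin{Lem}\label{vanish}
Suppose that $(U,D)$ is not good.
Then there are $U'\in\UF$ with $U'\sub U$ and $r\ge0$ such that every finite set $S\sub\Gamma$ lies in a finite set $S^+$ with the following property.
If a cocycle $\alpha$ on $(S^+,U)$ is carried by a set $Y$ of diameter at most~$D$, then its restriction to $(S,U')$ is the coboundary of a cochain carried by $B_r(Y)$.
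\end{Lem}

\begin{proof}
It suffices to prove the variant in which $\alpha$ is carried by $U[D]$ and the required cochain is carried by $B_r(1)$.
Indeed, by $(*)$ a cocycle carried by $Y$ is a sum of cocycles carried by the $U$-components of~$Y$.
Components that miss $S$ contribute nothing on~$S$, and a component that contains $x\in S$ lies in $xU[D]$.
So we may translate by $x\inv$, apply the variant to $x\inv S$, and take for $S^+$ the union of the sets $x(x\inv S)^+$ over $x\in S$.

We shall use prisms.
Let $f_0,\ldots,f_m\colon S\to\Gamma$ be maps that send cubes of $(S,U')$ to cubes of $(\Gamma,U)$, such that $f_0$ is the inclusion and $f_i(y)\inv f_{i+1}(y)\in U$ for all $y\in S$ and $i<m$.
Put $S^+=\bigcup_i f_i(S)$.
For a cube $q$ of $(S,U')$ let $P_iq$ be the cube of $(S^+,U)$ with bottom face $f_iq$ and top face $f_{i+1}q$.
Define $\beta(q)=\sum_{i<m}\alpha(P_iq)$.
Summing the equations $\nabla\alpha(P_iq)=0$ gives
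\begin{equation}\label{prism}
\nabla\beta(q)=\alpha(q)+\alpha(f_mq).
\end{equation}

Suppose first that (a) fails for some~$R$.
Put $U'=U$ and $r=R+D$.
Given~$S$, choose $U_1\in\UF$ with $y\inv U_1y\sub U$ for all $y\in S$.
As $U_1[R]$ is symmetric and not contained in $S\,U[D]$, it has an element $g$ with $g\inv\notin S\,U[D]$.
This means that $gS$ misses $U[D]$.
Let $1=g_0,\ldots,g_m=g$ be a $U_1$-walk of diameter at most $R$, and put $f_i(y)=g_iy$.
These maps are as required above, and $\alpha(f_mq)=0$ for all~$q$.
So $\nabla\beta=\alpha$ on $(S,U)$.
If $\beta(q)\ne0$, then some $g_iq$ lies in $U[D]$, and hence $q$ lies in $B_r(1)$.

Suppose now that (b) fails, say $g\in U[R]\sm U_1[2r]\,U[2D]$ with $r=R+D$ and $U_1\in\UF$.
Let $1=g_0,\ldots,g_m=g$ be a $U$-walk of diameter at most~$R$.
Choose $U'\in\UF$ with $U'\sub U_1$ and $g_i\inv U'g_i\sub U$ for all~$i$.
This time we multiply from the right and put $f_i(y)=yg_i$.
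Again \eqref{prism} holds and $\beta$ is carried by $B_r(1)$.
The cochain $q\mapsto\alpha(f_mq)$ is carried by $U[D]g\inv$.

Let $B$ be the union of those $U'$-components of $B_r(1)$ that meet $U[D]$.
Then $B$ misses $U[D]g\inv$.
Otherwise a $U'$-walk in $B_r(1)$ would join $wg\inv$ to $w'$ for some $w,w'\in U[D]$, so that $gw\inv w'\in U_1[2r]$, against the choice of~$g$.
Let $\beta'$ agree with $\beta$ on the cubes in $B$ and vanish elsewhere.
If $q$ has a face in~$B$, then $\nabla\beta'(q)=\nabla\beta(q)$ by $(*)$, and $\alpha(f_mq)=0$.
Hence $\nabla\beta'(q)=\alpha(q)$.
If $q$ has positive dimension and no face in~$B$, then both sides vanish.
In dimension zero, \eqref{prism} says that two cochains with disjoint carriers agree, so both are zero.
Thus $\nabla\beta'=\alpha$ on $(S,U')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{approx}]
If $(U,D_1)$ is good, then $U$ and every large enough $D\ge3D_1$ satisfy the theorem with $R'=2R+2D_1$.
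Indeed, (b) gives~(ii), and (b) together with (a), applied to $R'$, gives~(i).
So let us suppose that no pair is good.

Let $n$ be the asymptotic dimension of~$X$.
Fix $U_0\in\UF$ and put $s=\sup_{u\in U_0}|u|$.
Pulling back a partition of $X$, we find a partition $\PF$ of $\Gamma$ into sets of diameter at most some $D_0$ such that each set of diameter at most $(n+1)s$ meets at most $n+1$ parts.
For a finite non-empty set $\sigma\sub\PF$ let $Y_t(\sigma)=\bigcap_{P\in\sigma}B_t(P)$.
This set has diameter at most $D_0+2t$.
We write $\tau\succ\sigma$ if $\tau$ arises from $\sigma$ by adding one part.

\begin{Claim}
For each $k=n,\ldots,0$ there are $U\in\UF$ and $t\ge0$ with the following property.
For every finite $S\sub\Gamma$ there are $(|\sigma|-1)$-cochains $\alpha_\sigma$ on $(S,U)$, only finitely many of them non-zero, such that
\begin{enumerate}[1.]
\item $\sum_{P\in\PF}\alpha_{\{P\}}=1$, and $\nabla\alpha_\sigma=\sum_{\tau\succ\sigma}\alpha_\tau$ for all $\sigma$;
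\item $\alpha_\sigma$ is carried by $Y_t(\sigma)$;
\item $\alpha_\sigma=0$ if $|\sigma|>k+1$.
\end{enumerate}
\end{Claim}

\begin{proof}
For $k=n$ take $U=U_0$ and $t=ns$.
If $|\sigma|=j+1$ and $q$ is a $j$-cube, let $\alpha_\sigma(q)$ be the parity of the number of chains $u_0<\ldots<u_j$ in $\{0,1\}^j$ for which $\sigma$ is the set of parts containing $q(u_0),\ldots,q(u_j)$.
These chains are the top simplices of the standard triangulation of the cube, which restricts to the standard triangulation of each face.
So the formula for $\nabla\alpha_\sigma$ just says that the simplicial map sending each vertex to its part induces a chain map modulo~$2$.
Each $\alpha_{\{P\}}$ is the indicator function of~$P$.
Properties 2 and 3 follow from the choice of~$\PF$, as any $n+2$ consecutive points of such a chain have images within distance $(n+1)s$ of each other.

Now let the claim hold for some $k\ge1$, with $U$ and~$t$.
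Lemma~\ref{vanish}, applied to $(U,D_0+2t)$, gives $U'$ and~$r$.
Given $S$, take the cochains $\alpha_\sigma$ on $(S^+,U)$.
For $|\tau|=k+1$ the cochain $\alpha_\tau$ is a cocycle.
So on $(S,U')$ we have $\alpha_\tau=\nabla\beta_\tau$ with $\beta_\tau$ carried by $Y_{t+r}(\tau)$; we choose $\beta_\tau=0$ if $\alpha_\tau=0$.
Restrict all cochains to $(S,U')$, replace these $\alpha_\tau$ by zero, and for $|\sigma|=k$ replace $\alpha_\sigma$ by the cocycle
$$\alpha_\sigma+\sum_{\tau\succ\sigma}\beta_\tau.$$
For $|\rho|=k-1$ the sum $\sum_{\sigma\succ\rho}\alpha_\sigma$ does not change, because each $\beta_\tau$ with $\tau\supseteq\rho$ occurs in it twice.
This includes the sum $\sum_P\alpha_{\{P\}}$ if $k=1$.
So the claim holds for $k-1$, with $U'$ and $t+r$.
\end{proof}

Take $U$ and $t$ from the claim for $k=0$, and apply Lemma~\ref{vanish} to $(U,D_0+2t)$ and $S=\{1\}$.
The cochains $\alpha_{\{P\}}$ on $(S^+,U)$ are cocycles of dimension zero, so they all vanish at the identity of~$\Gamma$.
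But their sum is the constant function~$1$, a contradiction.
\end{proof}

\section{Quasi-isometries to Lie groups}

In this section we deduce Theorems~\ref{GY} and~\ref{homog}.
The later sections do not depend on it.
Call a closed normal subgroup $A\cong\real^N$ of a locally compact group $L$ {\em Euclidean} if conjugation by $L$ preserves a scalar product on~$A$.
We write $A$ additively, and $l\cdot a$ stands for $lal\inv$.
The first lemma is a reduction that is also made in~\cite[Section~5]{Hr}.

\begin{Lem}\label{euclid}
Let $L$ be a compactly generated locally compact group and let $K\sub L$ be compact and conjugation-invariant.
Then there is a continuous proper homomorphism $L\to L'$ with cocompact image that maps $K$ into a Euclidean subgroup of~$L'$.
\end{Lem}

\begin{proof}
The closed normal subgroup $M=\overline{\langle K\rangle}$ is compactly generated.
By Theorem~\ref{LC}\,(i) and~(ii) we may factor out a compact normal subgroup of $L$ and assume that $M=\real^n\times\ganz^m$.
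The action of $L$ on $M$ extends linearly to $A=\real^{n+m}$.
It preserves the compact spanning set~$K$, and hence a scalar product.
As $M$ acts trivially on~$A$, the set $\{(x,x\inv)\mid x\in M\}$ is a closed normal subgroup of $A\rtimes L$.
Let $L'$ be the quotient.
It contains $A$ as a Euclidean subgroup and $L$ as a closed subgroup, which is cocompact because $A/M$ is compact.
\end{proof}

A model stays a model when it is composed with such a homomorphism, provided that $K$ contains its error set: a ball in $A$ serves as the new error set.
In the next two lemmas let $H$ be generated by an approximate subgroup $W$ and carry the word metric of~$W$.

\begin{Lem}\label{cobounded}
The group $H$ has a model $f\colon H\to L$ such that $L=f(H)Q$ for some compact set~$Q$.
\end{Lem}

\begin{proof}
Take a model from Theorem~\ref{Hrushovski} and replace its target by the closed subgroup generated by $f(W)\cup C$, which is compactly generated.
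By Lemma~\ref{euclid} there is then a model whose error set $C$ lies in a Euclidean subgroup~$A$.
Choose one with $\dim A$ minimal.
As $f$ is a homomorphism modulo~$A$, we may assume that $f(H)A$ is dense in~$L$.
If $A=0$ we are done, so let $A\ne0$.

Let $\Sigma$ be the set of limits of sequences $a_i/\|a_i\|$, where $a_i\in A$, $\|a_i\|\to\infty$, and $a_il_i=f(h_i)$ for some $h_i\in H$ and a relatively compact sequence $(l_i)$.
Multiplying the $h_i$ from the left shows that $\Sigma$ is invariant under $f(H)$.
So $\overline\Sigma$ is invariant under the closure of the image of $L$ in the orthogonal group of~$A$.
Inverting the $h_i$ now shows that $\overline\Sigma=-\overline\Sigma$.
The orthogonal complement $A_1$ of $\Sigma$ is normal in~$L$.
As $A_1$ misses $\Sigma$, a subset of $f(H)$ that is relatively compact modulo $A_1$ is relatively compact.
Hence $f$ is still a model modulo~$A_1$, and $A_1=0$ by minimality.
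So $\overline\Sigma$ is symmetric and spans~$A$.
Thus there are $\varepsilon>0$ and a finite set $\Sigma_0\sub\Sigma$ such that for every unit vector $v\in A$ some $u\in\Sigma_0$ satisfies $\langle u,v\rangle\le-4\varepsilon$.

Let $\Omega$ be a compact identity neighbourhood in $L$ whose elements move unit vectors of $A$ by at most~$\varepsilon$.
By density, each compact subset of $L$ is covered by finitely many sets $f(h)\inv A\Omega$, and also by finitely many sets $A\Omega f(h)\inv$.
Write $A_{\le t}$ for the ball of radius $t$ about $0$ in~$A$.
The first covering gives a constant $b$ with $C\sub A_{\le b}$ such that for each $l\in\Omega^2$ some $h\in H$ satisfies $f(h)l\in A_{\le b}\Omega$.
The second shows that in the definition of $\Sigma$ we may take $l_i\in\Omega$: pass to a subsequence and multiply the $h_i$ by a fixed element from the right, which changes the $a_i$ by a bounded amount.
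So for each $u\in\Sigma_0$ there is an $h_u\in H$ with $f(h_u)=a_ul_u$, where $l_u\in\Omega$, $\varepsilon\|a_u\|\ge3b+1$, and $a_u/\|a_u\|$ is within $\varepsilon$ of~$u$.
Put $t=\max_u\|a_u\|/(2\varepsilon)$.

Let $l\in L$.
By density there are $g\in H$ and $a\in A$ with $f(g)l\in a\Omega$.
Suppose that $\|a\|>t$, and choose $u\in\Sigma_0$ for $v=a/\|a\|$.
Then $\langle a_u,l_u\cdot a\rangle\le-2\varepsilon\|a_u\|\|a\|$, and so $a'=a_u+l_u\cdot a$ satisfies $\|a'\|\le\|a\|-\varepsilon\|a_u\|$.
We have $f(h_u)f(g)l\in a'\Omega^2$.
Hence for a suitable $h\in H$ we obtain
$$f(hh_ug)\,l\in C^2f(h)f(h_u)f(g)\,l\sub A_{\le\|a'\|+3b}\,\Omega\sub A_{\le\|a\|-1}\,\Omega.$$
Repeating this step, we find a $g\in H$ with $f(g)l\in A_{\le t}\Omega$.
So $Q=C^2A_{\le t}\Omega$ is as required.
\end{proof}

\begin{Lem}\label{Lie}
Suppose that the action of $H$ on itself has a neighbourhood system $\UF$ such that $\langle U\rangle$ acts coboundedly on $H$ for every $U\in\UF$.
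Then $H$ is quasi-isometric to a connected Lie group.
\end{Lem}

\begin{proof}
Take $f\colon H\to L$ from Lemma~\ref{cobounded}.
Then $L$ is compactly generated, and taking inverses shows that $L=Q'f(H)$ for a compact set~$Q'$.
Let $K=\bigcap_{U\in\UF}\overline{f(U)}$, a directed intersection of compact sets.
For $h\in H$ and $U\in\UF$ there is a $U'\in\UF$ with $hU'h\inv\sub U$, and thus $f(h)Kf(h)\inv\sub\overline{f(U)}C^4$.
By compactness, $f(h)Kf(h)\inv\sub KC^4$.
So all conjugates of $K$ lie in the compact set $Q'KC^4(Q')\inv$.
By Lemma~\ref{euclid} we may therefore assume that $K$ and $C$ lie in a Euclidean subgroup, and hence in the identity component~$L^\circ$.

By van Dantzig's theorem, $L$ has an open subgroup $L_1$ with $L_1/L^\circ$ compact.
As $K\sub L_1$, some $U\in\UF$ satisfies $f(U)\sub L_1$.
As $C\sub L_1$, we even have $f(\langle U\rangle)\sub L_1$.
Since $\langle U\rangle$ acts coboundedly on~$H$, the open subgroup $L_1$ is cocompact and so has finite index.
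Thus $L/L^\circ$ is compact, and by Theorem~\ref{LC}\,(iii) the group $L$ is quasi-isometric to a connected Lie group.
Finally, $f$ is a coarse equivalence between two word metrics, and hence a quasi-isometry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{GY}]
Apply Theorem~\ref{approx} to the system of all bounded symmetric identity neighbourhoods, and put $W=U[D]$ and $H=\langle W\rangle$.
The members $U'\sub U$ of this system form a neighbourhood system for the action of $H$ on itself.
Theorem~\ref{approx}\,(ii) gives $H=\langle U'\rangle W$ for each of them, so Lemma~\ref{Lie} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{homog}]
Connected Lie groups have finite asymptotic dimension~\cite{CG}.
Conversely, let the space $X$ have finite asymptotic dimension.
Let $\Gamma$ be its isometry group and let $\UF$ be the system of Example~\ref{system}, with $c=1$ and $\kappa=\aleph_0$.

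For $U\in\UF$ the space $X$ is a countable union of sets $To$ with $T\inv T\sub U$.
By Baire's theorem one of them is dense in some ball.
So $Uo$ is dense in an open ball of some radius $\varepsilon>0$ about~$o$.
As $X$ is geodesic, $U^mo$ is dense in the open ball of radius $m\varepsilon$ about~$o$.
In particular, $\langle U\rangle o$ is dense in~$X$.

Now take $U$ and $D$ from Theorem~\ref{approx}, and put $W=\{g\in\Gamma\mid|g|\le D+1\}$.
This set generates~$\Gamma$, and its word metric is quasi-isometric to~$X$.
For large $m$, every element of $W^2$ is within distance $1$ of an element of $U^m\sub U[mD]$.
So $W$ is an approximate subgroup by Theorem~\ref{approx}\,(i), and Lemma~\ref{Lie} applies to~$\Gamma$.
\end{proof}

\section{Cobounded actions on hyperbolic graphs}

Our aim in this section is Theorem~\ref{discrete}, and we work under its assumptions.
Then $\Gamma$ is of general type.
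Let $\UF$ be the neighbourhood system of Example~\ref{system}, take $U$ and $D$ from Theorem~\ref{approx}, and put $H=\langle U\rangle$.

\begin{Lem}\label{limitset}
If $H$ is unbounded, then $\Lambda(H)$ is infinite.
\end{Lem}

\begin{proof}
Given $g\in\Gamma$, choose $U'\in\UF$ with $U'\sub gUg\inv$.
Theorem~\ref{approx}\,(ii) gives $H\sub gHg\inv U[D]$.
So $Ho$ lies within distance $|g|+D$ of $gHo$, and $\Lambda(H)\sub g\Lambda(H)$.
Hence the non-empty set $\Lambda(H)$ is $\Gamma$-invariant, and thus infinite.
\end{proof}

The next lemma transfers the finiteness in Theorem~\ref{approx}\,(i) from $H$ to the whole graph.

\begin{Lem}\label{locfin}
If $H$ is unbounded, then $G$ is quasi-isometric to a locally finite graph.
\end{Lem}

\begin{proof}
By Lemma~\ref{limitset} there is an $M$ such that $H$ contains triples $h_1,h_2,h_3$ with all $|h_j|$ arbitrarily large and $(h_jo|h_ko)_o\le M$ for $j\ne k$.
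We show that every bounded subset of $\Gamma o$ with pairwise distances greater than $2M+4\delta$ is finite.
Then we may take a maximal subset of $\Gamma o$ with such distances and join any two of its points whose distance is at most a large constant.
This gives the required graph.

Let $r\ge0$ and put $e=2r+4D$.
Choose a triple as above with $|h_j|>e+M+2\delta$.
It lies in some $U[R]$; let $R'$ be as in Theorem~\ref{approx}.
Cover $U[R'+2r]$ by $N$ left translates of $U[D]$.
Let $F\sub\Gamma$ consist of $N^3+1$ elements $g$ with $|g|\le r$.
We have to find two of them at distance at most $2M+4\delta$.

Choose $U'\in\UF$ with $gU'g\inv\sub U$ for all $g\in F$.
By Theorem~\ref{approx}\,(ii) there are $p_j\in U'[R']$ with $d(p_j,h_j)\le D$.
Conjugating a $U'$-walk from $1$ to $p_j$ shows that $gp_jg\inv\in U[R'+2r]$ for all $g\in F$.
So there are distinct $g,g'\in F$ such that, for each $j$, the elements $gp_jg\inv$ and $g'p_j(g')\inv$ lie in a common translate of $U[D]$.
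As $d(gh_j,gp_jg\inv)\le D+r$, and likewise for $g'$, the vertices $y_j=gh_jo$ and $y_j'=g'h_jo$ have distance at most~$e$.

Put $x=go$ and $x'=g'o$.
We have $(y_j|y_j')_{x'}\ge|h_j|-e>M+2\delta$, while $(y_j'|y_k')_{x'}\le M$ for $j\ne k$.
It follows that $(y_j|y_k)_{x'}\le M+2\delta$ for $j\neq k$.
Hence at most one $j$ satisfies $(y_j|x)_{x'}>M+3\delta$.
Similarly, at most one $j$ satisfies $(y_j|x')_x>M+\delta$.
For a remaining index $j$ we get
$$d(x,x')=(y_j|x)_{x'}+(y_j|x')_x\le2M+4\delta.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{discrete}]
If $H$ is unbounded, the assertion follows from Lemma~\ref{locfin} and Theorem~\ref{Margolis}.
So let $H$ be bounded, and choose $c$ with $VG=B_c(\Gamma o)$.
Join two cosets $gH$ and $g'H$ if the sets $gHo$ and $g'Ho$ have distance at most $2c+1$.
This defines a $\Gamma$-invariant graph on $\Gamma/H$, which has at most $\kappa$ vertices by Example~\ref{system}.
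A path of length $m\geq 1$ from $go$ to $g'o$ gives a walk of length at most $m$ from $gH$ to $g'H$.
Conversely, representatives of adjacent cosets have bounded distance, because $H$ is bounded.
So the graph is connected, and $gH\mapsto go$ is a quasi-conjugacy for any choice of representatives.
\end{proof}

\section{Boundary-transitive graphs}

Throughout this section and the next, let $\Gamma$ act on a hyperbolic graph $G$ such that $\Lambda=\Lambda(\Gamma)$ is infinite and consists of fewer than $\cont$ orbits.

\begin{Lem}\label{dense}
Let $\Delta\le\Gamma$ have index less than $\cont$.
Then there are a bounded set $B\sub\Delta$ and a non-empty open set $O\sub\Lambda$ such that $O\sub\overline{B\xi}$ for all $\xi\in O$.
\end{Lem}

\begin{proof}
Put $\Delta_n=\{g\in\Delta\mid|g|\le n\}$ and $E_n=\{(\xi,\eta)\in\Lambda^2\mid\eta\in\overline{\Delta_n\xi}\}$.
As $\Delta_n$ acts by uniformly bi-Lipschitz maps, $E_n$ is closed and symmetric.
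The space $\Lambda$ is complete and perfect.
If all $E_n$ were nowhere dense, Mycielski's theorem~\cite{My} would give $\cont$ points no two of which are related by any~$E_n$.
But $\Delta$ has fewer than $\cont$ orbits on~$\Lambda$.
So some $E_n$ contains a non-empty open set $O\times O'$, and $B=\Delta_{2n}$ is as required.
\end{proof}

For a hyperbolic element $a\in\Gamma$, call a geodesic {\em $(a,C)$-axial} if it lies in $B_C(g\langle a\rangle o)$ for some $g\in\Gamma$.

\begin{Lem}\label{place}
Let $a\in\Gamma$ be hyperbolic, let $B\sub\Gamma$ be bounded and let $M\ge0$.
There is a $C$ such that every $o$--$y$ geodesic is $(a,C)$-axial whenever $(o|\eta)_y\le M$ for some $\eta\in\overline{Ba^+}$.
\end{Lem}

\begin{proof}
Choose $b\in B$ and $k\in\nat$ with $(\eta|ba^ko)_y>M+\delta$.
Then $(o|ba^ko)_y\le M+\delta$.
So $o$ and $y$ are uniformly close to a geodesic from $bo$ to $ba^ko$, and hence so is every $o$--$y$ geodesic.
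The assertion follows from the stability of quasi-geodesics.
\end{proof}

\begin{Lem}\label{axial}
If $\Gamma$ is of general type and $a\in\Gamma$ is hyperbolic, then there is a $C$ such that every geodesic with both ends in $\Gamma o$ is $(a,C)$-axial.
\end{Lem}

\begin{proof}
Take $B$ and $O$ from Lemma~\ref{dense} for $\Delta=\Gamma$, and choose a hyperbolic $t\in\Gamma$ with $t^+,t^-\in O$.
Then $\Lambda=O\cup t^{-n}O$ for some~$n$.
So the bounded set $B'=\{1,t^{-n}\}B\{1,t^n\}$ satisfies $\overline{B'a^+}=\Lambda$.
For $g\in\Gamma$, one of the two points $\eta=ga^\pm$ satisfies $(o|\eta)_{go}\le(a^+|a^-)_o+\delta$.
Now apply Lemma~\ref{place} to~$B'$.
\end{proof}

Next we find a cut. This is where the number of vertices matters.

\begin{Lem}\label{cut}
Let $\Gamma$ act coboundedly and let $|VG|<\cont$.
Then there are a hyperbolic $a\in\Gamma$ and an $r$ such that, for all $i\le0\le k$, every path from $a^io$ to $a^ko$ meets $B_r(o)$.
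If $\Gamma$ fixes $\omega\in\partial G$, we may choose $a$ with $a^-=\omega$.
\end{Lem}

\begin{proof}
Let $t\in\Gamma$ be hyperbolic, and choose $o'=t^no$ with $(t^+|o')_o>(t^-|o')_o+2\delta$.
Let $\Delta$ be the subgroup that fixes both $o$ and~$o'$.
The function $\eta\mapsto(\eta|o')_o$ is $\Delta$-invariant, so it varies by at most $2\delta$ on the closure of a $\Delta$-orbit.
Hence no $\Delta$-orbit is dense in $\partial G=\Lambda$.

By Lemma~\ref{dense} there are $\xi\in\partial G$ and $T$ such that $Y=\overline{\Delta\xi}$ contains all $\eta$ with $(\xi|\eta)_o>T$.
If $\Gamma$ fixes $\omega$, we choose $\xi\ne\omega$.
Then $\omega\notin Y$, as $(\cdot|\omega)_o$ is constant on $\Delta\xi$.
We claim that
\begin{equation}\label{gap}
(\eta|\eta')_o\le T+\delta\quad\text{for all }\eta\in Y\text{ and }\eta'\in\partial G\sm Y.
\end{equation}
Otherwise choose $h\in\Delta$ with $(h\xi|\eta)_o>T+\delta$.
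Then $(\xi|h\inv\eta')_o=(h\xi|\eta')_o>T$, and so $\eta'\in hY=Y$, a contradiction.
Thus $Y$ and its complement are open and non-empty.
Theorem~\ref{Gromov} gives a hyperbolic $a\in\Gamma$ with $a^+\in Y$ and $a^-\notin Y$, where $a^-=\omega$ if $\omega$ is fixed.

Every vertex $v$ is uniformly close to some $go$, and one of the points $ga^\pm$ has bounded Gromov product with $o$ at~$v$.
So there are a constant $M$ and points $\eta_v\in\partial G$ with $(v|\eta_v)_o\ge d(o,v)-M$ for all $v\in VG$.
If $v$ and $w$ are adjacent vertices outside $B_r(o)$, then $(\eta_v|\eta_w)_o\ge r-M-2\delta$.
For large $r$, it follows from \eqref{gap} that along any path avoiding $B_r(o)$ the points $\eta_v$ lie all in $Y$ or all outside~$Y$.
As $k\to\pm\infty$, the points $\eta_{a^ko}$ converge to~$a^\pm$.
This proves the assertion if $|i|$ and $k$ are both large.
We enlarge $r$ so that $B_r(o)$ contains the finitely many remaining vertices $a^ko$.
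\end{proof}

\begin{Lem}\label{tree}
Let $a$ be as in Lemma~\ref{cut}.
If there is a $C$ such that every geodesic is a concatenation of at most two $(a,C)$-axial geodesics, then $G$ is quasi-isometric to a tree.
\end{Lem}

\begin{proof}
Let $x$ lie on an $(a,C)$-axial $y$--$z$ geodesic.
Then $y$ and $z$ are within distance $C$ of vertices $ga^io$ and $ga^ko$, and $x$ is uniformly close to $ga^jo$ for some $j$ between $i$ and~$k$.
By Lemma~\ref{cut}, translated by $ga^j$, there is a constant $r_1\in\nat$ such that every $y$--$z$ path meets $B_{r_1}(x)$.

Now let an arbitrary $y$--$z$ geodesic be divided at $m$ into two axial parts, and let $x$ lie between $y$ and $m$ with $d(x,m)>r_1$.
Any $y$--$z$ path, followed by the part from $z$ to~$m$, meets $B_{r_1}(x)$.
That part avoids this ball, so the path itself meets it.
The same holds on the other side of~$m$.
Every vertex of the geodesic is within distance $r_1+1$ of such a vertex $x$, of~$y$, or of~$z$.
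Hence Theorem~\ref{Manning} applies.
\end{proof}

We can now prove a stronger form of Theorem~\ref{main}.

\begin{Tm}\label{general}
Let $\Gamma$ act on a hyperbolic graph $G$, let the action be of general type, and suppose that $\Lambda(\Gamma)$ consists of fewer than $\cont$ orbits.
Then the following holds for every $x\in VG$ and all large~$R$.
\begin{enumerate}[(a)]
\item The graph $G(x,R)$ is connected and quasi-isometrically embedded in~$G$. It contains a tail of every geodesic ray that converges to a point of $\Lambda(\Gamma)$.
\item If $|VG|<\cont$, then $G(x,R)$ is quasi-isometric to a tree.
\item If $G$ has finite asymptotic dimension and is quasi-isometric to a graph with fewer than $\cont$ vertices, then $G(x,R)$ is quasi-isometric to a tree or to a rank one symmetric space of non-compact type.
\end{enumerate}
\end{Tm}

\begin{proof}
Take $o=x$.
By Lemma~\ref{axial}, all geodesics between vertices of $\Gamma o$ lie in $G(o,C)$.
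So for $R\ge C$ the distances in $G(o,R)$ exceed those in $G$ by at most~$4R$.
If a geodesic ray converges to $\eta\in\Lambda$, then all but finitely many of its vertices $v$ satisfy $(o|\eta)_v\le2\delta$.
Choosing $go$ close to $\eta$ gives $(o|go)_v\le3\delta$, and so $v$ lies in $G(o,C+4\delta)$.
This proves~(a).

For the rest we may replace $G$ by $G(o,R)$, on which $\Gamma$ acts coboundedly.
Every geodesic is now uniformly close to one with both ends in $\Gamma o$.
So (b) follows from Lemmas~\ref{axial}, \ref{cut} and~\ref{tree}.

In the situation of~(c), suppose that $G$ is not quasi-isometric to a symmetric space of rank one.
By Theorem~\ref{discrete} the action is quasi-conjugate to an action on a graph with fewer than $\cont$ vertices.
A quasi-conjugacy induces an equivariant homeomorphism of the boundaries, so (b) applies to that graph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
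The limit set of $\Aut(G)$ is non-empty by Theorem~\ref{Gromov}, so by transitivity it is all of $\partial G$.
No boundary point is fixed, so the action is of general type and Theorem~\ref{general} applies.
\end{proof}

\section{On the stabilizer of a boundary point}

It remains to treat groups with a fixed point in Theorem~\ref{small}.

\begin{Lem}\label{focal}
Let $\Gamma$ act coboundedly and fix $\omega\in\partial G$, and let $a\in\Gamma$ be hyperbolic with $a^-=\omega$.
Then there is a $C$ such that every geodesic is a concatenation of at most two $(a,C)$-axial geodesics.
\end{Lem}

\begin{proof}
Divide a $y$--$z$ geodesic at a centre $m$ of the triangle $y,z,\omega$.
Then $(y|\omega)_m$ and $(z|\omega)_m$ are bounded in terms of~$\delta$.
We can move $m$ close to~$o$, so it suffices to treat the $o$--$y$ geodesics with $(y|\omega)_o\le M$, for a constant~$M$.
We may assume that $d(o,y)$ is large.

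Choose $go$ uniformly close to $y$ and put $\eta=ga^+$.
As $g$ fixes $\omega$, we have $(\eta|\omega)_y\le M_1$ for a constant~$M_1$.
Since $(o|\omega)_y$ is large, this gives $(o|\eta)_y\le M_1+\delta$.
Thus $(y|\eta)_o$ is large, which gives $(\eta|\omega)_o\le M+\delta$.
So $a^+$ and all the points $\eta$ arising in this way lie in a set $K$ that avoids a neighbourhood of~$\omega$.

Take $B$ and $O$ from Lemma~\ref{dense} for $\Delta=\Gamma$, and choose a hyperbolic $t\in\Gamma$ with $t^+\in O\sm\{\omega\}$.
Then $t^-=\omega$, so $t^nK\sub O$ for some~$n$.
Hence $K\sub\overline{t^{-n}Bt^na^+}$, and Lemma~\ref{place} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{small}]
If the group is of general type, apply Theorem~\ref{general}\,(b).
Otherwise it fixes a boundary point, and we apply Lemmas~\ref{cut}, \ref{focal} and~\ref{tree}.
\end{proof}

We finish with examples for the assumptions of our theorems.

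\begin{Exam}
Regard a geodesic space as a graph by joining points at distance at most~$1$.
\begin{enumerate}[(i)]
\item The hyperbolic plane has $\cont$ points and is boundary-transitive. So the bound on the number of vertices in Theorem~\ref{small} is optimal.
\item The countable group generated by $z\mapsto z+1$ and $z\mapsto2z$ acts coboundedly on the upper half-plane and fixes~$\infty$. An orbit, with edges between points whose distance is at most a large constant, is a countable graph quasi-isometric to the hyperbolic plane. So the bound on the number of orbits is optimal too.
\item The separable infinite-dimensional real hyperbolic space is boundary-transitive, and its boundary is connected and not compact. So Theorem~\ref{main} needs finite asymptotic dimension. In view of Theorem~\ref{small}, so does Theorem~\ref{discrete}.
\item Let $\ganz$ act on $\real\times{\mathbb Q}_2$ by a contracting automorphism. The semidirect product is a hyperbolic locally compact group~\cite{CCMT}. It has two orbits on its boundary, the one-point compactification of $\real\times{\mathbb Q}_2$. Again in view of Theorem~\ref{small}, fixed points must be excluded in Theorem~\ref{discrete}.
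\item A complete homogeneous $\real$-tree with branch points has asymptotic dimension one, but it contains bounded infinite sets with arbitrarily large pairwise distances. So Theorem~\ref{homog} needs separability.
\end{enumerate}
\end{Exam}

We do not know whether the cardinality assumption in Theorem~\ref{main} can be omitted.

\end{document}
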